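\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\tail}{\operatorname{tail}}
\newcommand{\IndPar}{\mathit{IndPar}}

\title{Truly Exponential Size Lower Bounds for OBDD-Based\\
Proofs of Unsatisfiability with Dynamic Reordering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct unsatisfiable CNFs of constant width and size $N$ whose tree-like
OBDD refutations have size $2^{\Omega(N)}$, even when every line has its own
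variable order and every sound inference from two lines is allowed. The bound is
optimal up to the constant in the exponent, and it applies to symbolic quantifier
elimination algorithms with unrestricted dynamic reordering. It improves
Segerlind's bound of $2^{\Omega(\sqrt[7]{N/\log N})}$ for one order, and it
removes the logarithmic limit on the number of orders in the later bound of Buss,
Itsykson, Knop, Riazanov and Sokolov. The same theorem gives $2^{\Omega(N)}$ for
DAG-like refutations with any fixed number of orders. The proof also yields an
explicit monotone function on $N$ bits that requires monotone circuits of size
$2^{\Omega(N)}$.
\end{abstract}

\section{Introduction}

A number of satisfiability algorithms work by representing clauses as ordered
binary decision diagrams (OBDDs)~\cite{Bry}, conjoining the diagrams, and
quantifying variables away. On an unsatisfiable input, such an algorithm produces
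a refutation in the proof system of Atserias, Kolaitis and Vardi~\cite{AKV}. A
lower bound on refutation size is therefore an unconditional lower bound on its
running time.

Segerlind~\cite{Seg} gave CNFs of size $N$ whose tree-like refutations in this
system have size $2^{\Omega(\sqrt[7]{N/\log N})}$, whichever variable order is
used. He asked for a stronger bound, for a bound on DAG-like refutations, and for
a bound that survives changes of order during the refutation. We prove one
theorem that addresses all three questions and has the optimal exponent.

\subsection{Reordering and Reuse in OBDD-Based Proofs}

Two features can be added to the tree-like, single-order system.

\medskip\noindent{\bf Reordering.}
OBDD packages can change the variable order as they run. The corresponding proof
rule replaces an OBDD by an equivalent OBDD in another order, and it is known to
make the proof system strictly stronger~\cite{BIKS}. The usual lower bound
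arguments cut the order in two and give one part to each of two communicating
players. After a reordering, that cut no longer helps.

\medskip\noindent{\bf Reuse.}
In a DAG-like refutation a derived line may serve as a premise many times. We
call such a line \emph{shared}. A tree-like refutation has no shared lines.

\medskip
Our theorem allows both features. Its only restriction is on the number of
different orders used by the \emph{shared} lines.

\subsection{The Result and Its Relation to Earlier Work}

For every $k\ge 0$ and all large $n$ we construct an unsatisfiable CNF of width
$O(k+1)$ and size $2^{O(k+1)}n$. Every OBDD refutation of it whose shared lines
use at most $k$ orders has size greater than $2^n$ (Theorem~\ref{main}). In terms
of the size $N$ of the CNF, this gives the following bounds.
\begin{enumerate}
\item Tree-like refutations with arbitrarily many orders require size
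$2^{\Omega(N)}$. Hence symbolic quantifier elimination requires time
$2^{\Omega(N)}$ under every clause schedule and every reordering heuristic.
\item For each constant $k$, DAG-like refutations with $k$ orders require size
$2^{\Omega(N)}$.
\item For each $\varepsilon>0$ there is $\delta>0$ such that DAG-like refutations
with $\delta\log N$ orders require size $2^{N^{1-\varepsilon}}$.
\end{enumerate}
The first two bounds are tight, because every unsatisfiable CNF of size $N$ has a
tree-like resolution refutation of size $2^{O(N)}$.

The closest earlier result on reordering is due to Buss, Itsykson, Knop, Riazanov
and Sokolov~\cite{BIKRS}. They prove an exponential lower bound for tree-like
refutations in which the number of orders is a small constant times the logarithm
of the number of variables. With unlimited reordering, exponential bounds were
known for the system without weakening or quantification~\cite{IKRS}, and for
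algorithms that keep a single OBDD and add clauses to it one at a
time~\cite{IKRS,IO}. The recent bounds of de Rezende, Engstr\"om, Ghannane and
Risse~\cite{REGR} for tree-like semantic proofs allow arbitrary orders, but they
apply only while every line is smaller than the CNF. To our knowledge, no
superpolynomial size bound was known for tree-like refutations with weakening and
unlimited reordering.

For DAG-like refutations in one arbitrary order, Kraj\'{\i}\v{c}ek~\cite{Kra}
proved a bound of $2^{N^{\Omega(1)}}$ by reduction to monotone circuits. Bounds
of this form also follow from lifting with polynomial-size
gadgets~\cite{GGKS,IR}. We know of no earlier bound of $2^{\Omega(N)}$ in the
presence of weakening, even for tree-like refutations in one order. The strongest
monotone circuit bound we know of is $2^{\Omega(\sqrt N)}$~\cite{She}, and our
argument improves this as well (Corollary~\ref{monotone}).

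\subsection{The Technique and Its Relation to Earlier Work}

The CNF is a system of parity equations on an expander, with each unknown
replaced by a gadget. As in~\cite{Seg,Kra}, a layer of indirection lets us place
the gadgets after seeing the orders. Once they are placed, an assignment consists
of a vector $x$ of pointers and a table $y$ of bits. For fixed $x$ we define a
signed measure $\nu_x$ on tables. The whole space has mass at least $1$, and the
tables falsifying any one clause have mass $0$. We show that the tables
falsifying any line of a small refutation have tiny mass, which fails at the last
line. The measure is built from the pseudo-distribution of Grigoriev~\cite{Gri}
and Schoenebeck~\cite{Sch}. Linear pseudo-measures have been used against static
and tree-like proofs in~\cite{RPR,REGR}.

Two lemmas drive the proof. The \emph{positivity lemma} says that a set defined
by three OBDDs, in any three orders, almost never has noticeably negative mass.
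Thus mass is nearly subadditive across an inference. Only three orders matter at
a time, so the total number of orders is irrelevant. Behind the lemma is an
approximation of rectangles by nonnegative combinations of small conjunctions, an
idea from~\cite{CLRS,GLMWZ,KMR}. We need it for gadgets of constant size and give
a short direct proof. Exponential bounds for linear and semidefinite relaxations,
which are results of the same kind, were obtained recently in~\cite{KL,BI}, and
we make no priority claim for this approximation.

Subadditivity suffices for a tree, but in a DAG the errors can double at every
step. The \emph{cleaning lemma}, our main new tool, reverses this growth. By
discarding a few tables, chosen independently of $x$, it turns a small mass into
a much smaller one. Discarding inputs at each node of a DAG goes back to
Razborov~\cite{Raz} and is central in~\cite{GGKS}. What is new is how they are
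chosen. For each $x$, small mass is certified by a small set of tables. We
discard the tables that lie in many certificates. Then we bound the remaining
mass by the \emph{intersection} of the certificates for two nearly independent
pointer vectors.

\subsection{Outline}

Sections~\ref{notation} and~\ref{system} give notation and define the proof
system. Section~\ref{cnf} constructs the CNF, and Section~\ref{layouts} places
its gadgets. Section~\ref{lower} states the two lemmas and derives the lower
bound from them. Section~\ref{decomp} develops the decomposition on which both
lemmas rest, and Sections~\ref{posproof} and~\ref{cleanproof} prove them.
Section~\ref{debrief} treats monotone circuits. Routine calculations are in the
Appendix.

\subsection{Open Questions}

We do not prove a lower bound for DAG-like refutations whose shared lines use
arbitrarily many orders. That is the main remaining problem, and
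Section~\ref{debrief} explains where our argument stops. Our constants, including
the clause width, are far too large to matter in practice. It would be
interesting to obtain the same bounds for $3$-CNFs, and in particular for random
$3$-CNFs, a case raised in~\cite{Seg}.

\section{Notation and Expander Background}\label{notation}

We write $[p]=\{1,\dots,p\}$ and $a^-=\max(-a,0)$. Random choices are uniform
unless stated otherwise, $\mu$ denotes uniform probability measure, and
$\|f\|^2=\E f^2$. A partial assignment $\rho\in\{0,1,*\}^p$ fixes the coordinates
in $\dom\rho$, and $|\rho|=|\dom\rho|$. The function $\one_\rho(z)$ indicates
that $z$ extends $\rho$. A \emph{rectangle} is a product of two sets. The size of
a CNF is its number of literal occurrences.

\begin{theorem}[Alon~\cite{Alon}]\label{expander}
For all sufficiently large $n$, one can construct in polynomial time a
$4$-regular graph $\Gamma$ on $n$ vertices whose adjacency eigenvalues, other
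than the first, have absolute value at most $7/2$.
\end{theorem}

We use two standard consequences of the eigenvalue bound (cf.~\cite{HLW}). Let
$\partial U$ be the set of edges leaving a vertex set $U$, and let $M$ be the
transition matrix of the random walk on $\Gamma$. Then
\begin{equation}\label{expansion}
|\partial U|\ge |U|/4\ \text{ if } |U|\le n/2,
\qquad\qquad
\|M^\kappa f-\E f\|\le (7/8)^\kappa\|f\|.
\end{equation}

The following absolute constants are fixed throughout:
\[
r=2^{22},\qquad \lambda=\frac1{8000r},\qquad t=32^{1/\lambda},\qquad
m=100^{t/\lambda},\qquad L=tm.
\]
We assume that $n$ is sufficiently large, and set
\[
\ell=2rn,\qquad D=n/100,\qquad \theta=100^{-t\ell}.
\]
These choices give
\begin{equation}\label{params}
\lambda\ell=D/40,\qquad m^{-\lambda\ell}=\theta,\qquad m^{-D/2}=\theta^{20}.
\end{equation}
We will often absorb a factor of at most $100^{t\ell}$ by giving up one power of
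$\theta$.

\section{The OBDD Refutation System with Reordering}\label{system}

An OBDD is a deterministic branching program that queries each variable at most
once on every path, always consistently with one linear order of the variables.
Its size $|F|$ is its number of nodes.

\begin{definition}
An \emph{OBDD refutation} of a CNF is a sequence of OBDDs $F_1,\dots,F_s$, each
with its own order, such that $F_s$ is identically $0$. Each line either is
equivalent to a clause of the CNF, or is \emph{inferred}: it is implied by the
conjunction of at most two designated earlier lines, its \emph{premises}. The
size of the refutation is $\sum_j|F_j|$. An inferred line is \emph{shared} if it
is used as a premise more than once.
\end{definition}

Conjunction, weakening (subsumption), projection and reordering are all
inferences in this sense.

An order \emph{separates} two disjoint sets of variables if all of one set
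precedes all of the other. The next lemma is the only property of OBDDs that we
use.

\begin{lemma}\label{rectangles}
Suppose that the order of an OBDD $F$ separates $A$ and $B$, and fix the
variables outside $A\cup B$. Then each of $F^{-1}(0)$ and $F^{-1}(1)$ is a
disjoint union of at most $|F|$ rectangles in $\{0,1\}^A\times\{0,1\}^B$.
\end{lemma}
\begin{proof}
By symmetry assume that $A$ comes first. Classify the assignments to $A$ by the
first node reached that is a sink or queries a variable of $B$. Within a class,
the output depends only on the assignment to $B$.
\end{proof}

\section{The Difficult CNF: Indirect Parity Principles}\label{cnf}

\subsection{The Parity Equations}

Give each of the $2n$ edges $e$ of $\Gamma$ a Boolean unknown $\zeta_e$, and
distinguish one vertex $v_0$. The \emph{equation at $v$} says that
$\bigoplus_{e\ni v}\zeta_e$ is $1$ if $v=v_0$ and $0$ otherwise. These are
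Tseitin's equations, and their sum is $0=1$. Let $\chi_v(\zeta)$ be $1$ if the
equation at $v$ holds and $-1$ if it fails. Define
\[
W_0(\zeta)=\sum_{U:\ |U|<n/2}\ \prod_{v\in U}\chi_v(\zeta).
\]

\begin{lemma}[cf.~\cite{Gri,Sch}; proof in the Appendix]\label{base}
The function $W_0$ is integer valued, $|W_0|\le 2^n$, and $\E W_0=1$. If a
partial assignment $\pi$ fixes fewer than $n/16$ edges, then
$\E[W_0\mid\pi]\ge0$. If moreover $\pi$ fixes the four edges at some vertex and
violates the equation there, then $\E[W_0\mid\pi]=0$.
\end{lemma}

\subsection{The CNF $\IndPar_{n,k}$}

Let $\kappa$ be the least positive integer such that
\begin{equation}\label{kappa}
2^{2k+10}(7/8)^{2\kappa}\le 1/200
\qquad\text{and}\qquad
4rL\,2^{-\kappa}\le 2^{-k-5}.
\end{equation}
Then $k+5\le\kappa=O(k+1)$. Designate one endpoint of each edge as its
\emph{home}. Partition $[\ell]$ into sets $R_e$ of size $r$, one for each edge.
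We call $i\in R_e$ a \emph{row} of $e$, and we call $(i,j)$ with $j\in[L]$ a
\emph{slot} of $e$. There are three kinds of variable.

\begin{enumerate}
\item \emph{Pool variables.} There are two disjoint pools $\cA$ and $\cB$. Each
pool consists of one \emph{bin} of $8^\kappa$ variables for every vertex of
$\Gamma$.
\item \emph{Address variables.} Each slot $(i,j)$ of an edge $e$ has two
addresses of $5\kappa$ bits, one for each pool. The first $2\kappa$ bits of an
address describe a walk of length $\kappa$ from the home of $e$. The other
$3\kappa$ bits name a variable in the bin where the walk ends. We write
$a_{ij}\in\cA$ and $b_{ij}\in\cB$ for the two variables named.
\item \emph{Offset variables.} Each edge $e$ has one variable $o_e$.
\end{enumerate}
The \emph{gadget} of $e$ is the function
\[
g_e=o_e\oplus\bigoplus_{i\in R_e}\bigoplus_{j\in[L]}(a_{ij}\wedge b_{ij}).
\]

Substitute $g_e$ for $\zeta_e$. The equation at $v$ can then be checked by a
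decision tree that reads the offsets and addresses of the four edges at $v$, and
then reads the pool variables they name. This tree has depth at most
$4+8rL(5\kappa+1)=O(k+1)$. For every $v$ and every rejecting path of its tree,
the CNF $\IndPar_{n,k}$ contains the clause that forbids the path.

The CNF is unsatisfiable, has width $O(k+1)$ and size $2^{O(k+1)}n$, and can be
constructed in time polynomial in $n$ and $2^k$. We regard every variable order
as an order on all the variables listed above.

\section{Variable Orders and Layouts}\label{layouts}

We first find large parts of the two pools that are separated by several given
orders. The argument is the standard one for oblivious branching programs
(cf.~\cite{AM}).

\begin{lemma}[proof in the Appendix]\label{halving}
Let $A$ and $B$ be disjoint sets of variables with sizes divisible by $2^h$. For
any $h$ orders there are subsets of $A$ and $B$, of sizes $|A|/2^h$ and
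$|B|/2^h$, that are separated by each of the orders.
\end{lemma}

Let $C$ be a subset of one pool, with density $\alpha$ in that pool. Write
$\omega_e(C)$ for the probability that a random address for a slot of $e$ names a
variable in $C$. The edge $e$ is \emph{fair} for $C$ if
$\alpha/2\le\omega_e(C)\le2\alpha$.

\begin{lemma}[proof in the Appendix]\label{fair}
\leavevmode
\begin{enumerate}
\item If $C$ has density at least $2^{-k-3}$, then at most $D/2$ edges are not
fair for $C$.
\item Fix the addresses of any collection of slots, and let $C$ be the set of
variables they name in one pool. Then $\omega_e(C)\le2^{-k-5}$ for every edge
$e$.
\end{enumerate}
\end{lemma}

From now on, fix $k$ orders. By Lemma~\ref{halving}, choose $A\subseteq\cA$ and
$B\subseteq\cB$, both of density $2^{-k}$, that are separated by all of them.
Call an edge \emph{live} if it is fair for both $A$ and $B$, and \emph{dead}
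otherwise. At most $D$ edges are dead. Since $\E W_0=1$, we can fix an assignment
$\pi_0$ to the dead edges with $\E[W_0\mid\pi_0]\ge1$.

\begin{definition}\label{layout}
A \emph{layout} is a partial assignment produced by the following experiment.
\begin{enumerate}
\item Go through the slots of the live edges, row by row. Choose the first
address of each slot uniformly among those that name a variable of $A$ not yet
named. Choose the second address in the same way with respect to $B$.
\item Set to $0$ every pool variable not named in step 1. Give the slots of dead
edges addresses that name such variables.
\item Set $o_e=0$ for live edges and $o_e=\pi_0(e)$ for dead edges.
\end{enumerate}
\end{definition}
By fairness and Lemma~\ref{fair}(2), the required addresses always exist.

Let $\cX=[L]^\ell$ be the set of \emph{pointer vectors} and
$\cY=(\{0,1\}^L)^\ell$ the set of \emph{tables}. Write
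$y[x]=(y_{i,x_i})_{i\in[\ell]}$. A pair $(x,y)$ completes a layout to a total
assignment: for every slot $(i,j)$ of a live edge, put
\[
a_{ij}=\one[x_i=j],\qquad b_{ij}=y_{ij}.
\]
This is well defined because these variables are distinct. Thus, given a layout,
every OBDD becomes a function on $\cX\times\cY$, where $x$ affects only variables
of $A$ and $y$ affects only variables of $B$. For $Q\subseteq\cX\times\cY$ we
write $Q(x)=\{y:(x,y)\in Q\}$.

For $z\in\{0,1\}^\ell$, define $\zeta(z)_e=\bigoplus_{i\in R_e}z_i$ if $e$ is
live and $\zeta(z)_e=\pi_0(e)$ if $e$ is dead. Under the assignment given by
$(x,y)$, the gadget $g_e$ takes the value $\zeta(y[x])_e$.

\section{Signed Masses and the Lower Bound}\label{lower}

\begin{definition}
Let $W(z)=W_0(\zeta(z))$, and write $\langle\rho\rangle=\E_z[W(z)\one_\rho(z)]$.
The \emph{mass} of a set $Y\subseteq\cY$ at $x\in\cX$ is
\[
\nu_x(Y)=\E_y\big[\one_Y(y)\,W(y[x])\big].
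\]
\end{definition}

Mass is additive over disjoint sets, but it can be negative. Say that a partial
assignment $\rho$ to the rows \emph{determines} an edge if the edge is dead or
$\rho$ fixes all of its rows.

\begin{lemma}\label{mass}
\leavevmode
\begin{enumerate}
\item $W$ is integer valued, $|W|\le2^\ell$, and $\nu_x(\cY)\ge1$ for every $x$.
\item If $\rho$ determines at most $4D$ edges, then $\langle\rho\rangle\ge0$. In
particular this holds whenever $|\rho|\le3D$.
\item Fix a layout, and let $Z\subseteq\cX\times\cY$ be the set where some given
clause of $\IndPar_{n,k}$ is false. Then $\nu_x(Z(x))=0$ for every $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Conditioned on $\rho$, the vector $\zeta(z)$ is fixed on the determined edges and
uniform on the others. Since $4D<n/16$ and at most $D$ edges are dead, parts 1
and 2 follow from Lemma~\ref{base} and the choice of $\pi_0$.

For part 3, let the clause come from the vertex $v$. If its addresses disagree
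with the layout, then $Z$ is empty. Otherwise, membership of $y$ in $Z(x)$
depends only on the rows of the edges at $v$. Fix these rows in any way that puts
$y$ in $Z(x)$. Then $\zeta(y[x])$ is fixed on at most $D+4<n/16$ edges, is
uniform on the others, and violates the equation at $v$. By Lemma~\ref{base} the
conditional expectation of $W(y[x])$ is $0$.
\end{proof}

The lower bound rests on the next two lemmas.

\begin{lemma}[``Positivity lemma'', proof in Section~\ref{posproof}]\label{positivity}
Fix at most three OBDDs, of size at most $2^n$ and in arbitrary orders, and
prescribe an output for each. Given a layout, let $Q\subseteq\cX\times\cY$ be the
set where all of them have their prescribed outputs. Let $G\subseteq\cY$ be any
set that depends only on the layout. Then, for a random layout and an independent
uniform $x$,
\[
\Pr\big[\nu_x(Q(x)\cap G)<-\theta^{13}\big]\le2^{-4n}.
\]
\end{lemma}
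The list of OBDDs may be empty, in which case $Q(x)\cap G=G$.

\begin{lemma}[``Cleaning lemma'', proof in Section~\ref{cleanproof}]\label{cleaning}
Every $Y\subseteq\cY$ has a subset $Y'$ with $\mu(Y\setminus Y')\le\theta$ and
\[
\Pr_x\big[\nu_x(Y)\le\theta^{10}\ \text{ and }\ \nu_x(Y')>\theta^{13}\big]\le2^{-\ell}.
\]
\end{lemma}

\subsection{The Lower Bound}

\begin{theorem}\label{main}
There is a constant $n_0$ such that for all $n\ge n_0$ and all $k\ge0$, every
OBDD refutation of $\IndPar_{n,k}$ whose shared lines use at most $k$ orders has
size greater than $2^n$.
\end{theorem}
\begin{proof}
Suppose that $F_1,\dots,F_s$ is such a refutation, of size $S\le2^n$. Carry out
the construction of Section~\ref{layouts} with $k$ orders that include those of
the shared lines. Given a layout, let $Z_j\subseteq\cX\times\cY$ be the set where
$F_j$ is $0$. Put $\gamma=\theta^{13}$.

\medskip\noindent\emph{Discarding tables.}
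For each layout we define $\cY=G_0\supseteq G_1\supseteq\dots\supseteq G_s$. If
line $j$ is not shared, let $G_j=G_{j-1}$. If it is shared, then by
Lemma~\ref{rectangles} the set $Z_j$ is a disjoint union of at most $|F_j|$
rectangles $X_{ja}\times Y_{ja}$. Let $C_{ja}=Y_{ja}\cap G_{j-1}$, let $C'_{ja}$
be the subset of $C_{ja}$ given by Lemma~\ref{cleaning}, and let
\[
G_j=G_{j-1}\setminus\bigcup_a\,(C_{ja}\setminus C'_{ja}).
\]
None of these sets depends on $x$. There are at most $S$ pairs $(j,a)$, so
$\mu(\cY\setminus G_s)\le S\theta$. Also,
\begin{equation}\label{cleaned}
Y_{ja}\cap G_q=C'_{ja}\cap G_q\qquad\text{for all }q\ge j.
\end{equation}

\medskip\noindent\emph{Choosing the layout and the pointers.}
We require the following for all $0\le q\le s$.
\begin{enumerate}
\item[(a)] $\nu_x(Q(x)\cap G_q)\ge-\gamma$ for every inferred line and each of
the at most eight sets $Q$ obtained by prescribing outputs for that line and its
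premises.
\item[(b)] $\nu_x(Z_j(x)\setminus G_q)\ge-\gamma$ for every clause line $j$.
\item[(c)] $\nu_x(C_{ja})\ge-\gamma$ and
$\nu_x(C'_{ja}\setminus G_q)\ge-\gamma$ for every pair $(j,a)$.
\item[(d)] For every pair $(j,a)$, if $\nu_x(C_{ja})\le\theta^{10}$ then
$\nu_x(C'_{ja})\le\gamma$.
\end{enumerate}
There are at most $10S(S+1)+2S\le22S^2$ requirements. By Lemmas~\ref{positivity}
and~\ref{cleaning}, each fails with probability at most $2^{-4n}$. Since
$22S^2\,2^{-4n}<1$, we can fix a layout and an $x$ that satisfy all of them.

Let line $j$ be inferred, and let $p$ range over its premises. By soundness,
$\sum_p\one_{Z_p}-\one_{Z_j}$ is a constant in $\{0,1,2\}$ on each nonempty set
$Q$ in (a). Therefore, for every $q$,
\begin{equation}\label{subadd}
\nu_x(Z_j(x)\cap G_q)\le\sum_p\nu_x(Z_p(x)\cap G_q)+16\gamma.
\end{equation}

\medskip\noindent\emph{The induction.}
Let $d_j=1$ if line $j$ is a clause or is shared, and let $d_j=1+\sum_pd_p$
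otherwise. For any inferred line $j$, the number $1+\sum_pd_p$ counts the nodes
of the tree obtained by unfolding the refutation from $j$, stopping at clauses
and at earlier shared lines. No line occurs twice as an internal node of this
tree. Hence $1+\sum_pd_p\le2S+1\le3S$. We prove by induction on $j$ that
\begin{equation}\label{invariant}
\nu_x(Z_j(x)\cap G_q)\le16S\gamma\,d_j\qquad\text{for all }q\ge j.
\end{equation}

If line $j$ is a clause, the left side is at most $\gamma$ by (b) and
Lemma~\ref{mass}(3). If line $j$ is inferred, then \eqref{subadd} and the
induction hypothesis give, for all $q\ge j-1$,
\begin{equation}\label{step}
\nu_x(Z_j(x)\cap G_q)\le16S\gamma\Big(1+\sum_pd_p\Big)\le48S^2\gamma.
\end{equation}
This proves \eqref{invariant} when line $j$ is not shared.

Now let line $j$ be shared. The set $Z_j(x)\cap G_{j-1}$ is the disjoint union of
the sets $C_{ja}$ with $x\in X_{ja}$. By \eqref{step} with $q=j-1$ and by (c),
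each of these sets has mass at most $48S^2\gamma+S\gamma\le\theta^{10}$. So (d)
gives $\nu_x(C'_{ja})\le\gamma$ for each of them. By \eqref{cleaned} and (c), it
follows that $\nu_x(Y_{ja}\cap G_q)\le2\gamma$ for $q\ge j$. Summing over the $a$
with $x\in X_{ja}$ gives $\nu_x(Z_j(x)\cap G_q)\le2S\gamma$. This completes the
induction.

\medskip
The last line has $Z_s(x)=\cY$, so $\nu_x(G_s)\le48S^2\gamma<1/2$. But
Lemma~\ref{mass}(1) gives $\nu_x(G_s)\ge1-2^\ell S\theta>1/2$, a contradiction.
\end{proof}

\section{Decomposing a Set Along Its Pointers}\label{decomp}

We will apply the results of this section to tables of several shapes. Let
$y=(y_1,\dots,y_p)$ consist of $p$ \emph{blocks} $y_i\in\{0,1\}^{m_i}$, where
every $m_i\ge m$. Let $x$ range over $\prod_i[m_i]$, and again write
$y[x]=(y_{i,x_i})_{i\in[p]}$.

\begin{definition}
For $\rho\in\{0,1,*\}^p$, an \emph{$(x,\rho)$-cascade} is a set of the form
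\[
K=\{\,y:\ y_{i,x_i}=\tau_i(y_{i+1},\dots,y_p)\text{ for all }i\in[p]\,\}.
\]
Here the \emph{rule} $\tau_i$ must be the constant $\rho_i$ if $i\in\dom\rho$,
and may be any Boolean function of the later blocks otherwise.
\end{definition}

\begin{lemma}\label{decomposition}
For every set $Y$ of tables, every $I\subseteq[p]$ and every $x$, there are
numbers $c_\rho\ge0$, indexed by $\rho\in\{0,1,*\}^p$, with the following
properties.
\begin{enumerate}
\item $\Pr_y\big[y\in Y\mid y[x]=z\big]=\sum_\rho c_\rho\one_\rho(z)$ for all
$z\in\{0,1\}^p$.
\item The quantity $\tail(Y,x,I)=\sum_{|\rho|>|I|+D}c_\rho$ satisfies
$\E_x\tail(Y,x,I)\le5^p\theta^{20}$.
\item $c_\rho\le2^p\mu(Y\cap K)$ for every $(x,\rho)$-cascade $K$.
\item If $\dom\rho=I$, then $c_\rho=2^p\mu(Y\cap K)$ for some
$(x,\rho)$-cascade $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
We eliminate the blocks one at a time. For a nonnegative function
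$f(y_i,\dots,y_p)$ and $\beta\in\{0,1\}$, define a function of the later blocks
by
\[
\mathsf A^i_\beta f=\E_{y_i}[\,f\mid y_{i,x_i}=\beta\,].
\]
Split it into a part that does not depend on $\beta$ and a remainder:
\[
\mathsf B^i_*f=
\begin{cases}
\min(\mathsf A^i_0f,\mathsf A^i_1f)&\text{if }i\notin I,\\
0&\text{if }i\in I,
\end{cases}
\qquad\qquad
\mathsf B^i_\beta f=\mathsf A^i_\beta f-\mathsf B^i_*f.
\]
The minimum is taken pointwise, and all these functions are nonnegative. Set
\[
c_\rho=\mathsf B^p_{\rho_p}\cdots\mathsf B^1_{\rho_1}\one_Y.
\]
Note that $c_\rho=0$ unless $I\subseteq\dom\rho$.

\medskip\noindent\emph{Part 1.}
Each $\mathsf A^i_\beta$ is linear, and
$\mathsf A^i_{z_i}f=\mathsf B^i_*f+\mathsf B^i_{z_i}f$. By induction on $i$,
\[
\mathsf A^i_{z_i}\cdots\mathsf A^1_{z_1}\one_Y
=\sum_{\rho_1\in\{z_1,*\}}\cdots\sum_{\rho_i\in\{z_i,*\}}
\mathsf B^i_{\rho_i}\cdots\mathsf B^1_{\rho_1}\one_Y.
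\]
The case $i=p$ is the claim.

\medskip\noindent\emph{Part 2.}
We have $\mathsf B^i_*f\le\E_{y_i}f$ and $\mathsf B^i_\beta f\le2\E_{y_i}f$.
Hence $\|\mathsf B^i_*f\|^2\le\|f\|^2$ and
$\|\mathsf B^i_\beta f\|^2\le4\|f\|^2$. For $i\notin I$ we also have
\[
\mathsf B^i_\beta f\le|\mathsf A^i_0f-\mathsf A^i_1f|
=2\,\big|\E_{y_i}[f\cdot(-1)^{y_{i,x_i}}]\big|.
\]
The functions $(-1)^{y_{i,j}}$, $j\in[m_i]$, are orthonormal. If $f$ does not
depend on $x_i$, then Bessel's inequality, applied for each value of the later
blocks, gives
\[
\E_{x_i}\|\mathsf B^i_\beta f\|^2\le\frac4m\|f\|^2\qquad(i\notin I).
\]
In the definition of $c_\rho$, the function to which $\mathsf B^i_{\rho_i}$ is
applied depends on $x$ only through $x_1,\dots,x_{i-1}$. We may therefore average
over $x_p,\dots,x_1$ in turn. For $I\subseteq\dom\rho$ this yields
\[
\E_xc_\rho^2\le4^{|\rho|}m^{-(|\rho|-|I|)}.
\]
When $|\rho|>|I|+D$, it follows that
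$\E_xc_\rho\le2^{|\rho|}m^{-D/2}=2^{|\rho|}\theta^{20}$. Finally,
$\sum_\rho2^{|\rho|}=5^p$.

\medskip\noindent\emph{Parts 3 and 4.}
For a rule $\tau_i$, define
\[
\mathsf A^i_{\tau_i}f
=2\,\E_{y_i}\big[f\cdot\one[y_{i,x_i}=\tau_i(y_{i+1},\dots,y_p)]\big].
\]
At each point this equals $\mathsf A^i_0f$ or $\mathsf A^i_1f$, according to the
value of $\tau_i$. These operators are monotone. If $K$ is the cascade with rules
$\tau_1,\dots,\tau_p$, then
\[
\mathsf A^p_{\tau_p}\cdots\mathsf A^1_{\tau_1}\one_Y=2^p\mu(Y\cap K).
\]
For an $(x,\rho)$-cascade we have
$\mathsf B^i_{\rho_i}f\le\mathsf A^i_{\tau_i}f$ for every $f\ge0$, so part 3
follows by induction.

If $\dom\rho=I$, then $\mathsf B^i_{\rho_i}=\mathsf A^i_{\rho_i}$ for $i\in I$.
For $i\notin I$, let $\tau_i$ select, at each value of the later blocks, a bit
that attains the minimum in the $i$th step of the definition of $c_\rho$. Then
every step is an equality, which proves part 4.
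\end{proof}

\begin{corollary}\label{negative}
Let $p\le\ell$, and let $W':\{0,1\}^p\to[-2^\ell,2^\ell]$ satisfy
$\E[W'\one_\rho]\ge0$ for all $|\rho|\le D$. Then for every set $Y$,
\[
\E_x\Big[\big(\E_y[\one_Y(y)W'(y[x])]\big)^-\Big]\le10^\ell\theta^{20}.
\]
\end{corollary}
\begin{proof}
Apply Lemma~\ref{decomposition} with $I=\emptyset$. Since $y[x]$ is uniform, the
inner expectation equals $\sum_\rho c_\rho\E[W'\one_\rho]$. This is at least
$-2^\ell\tail(Y,x,\emptyset)$, and part 2 of the lemma finishes the proof.
\end{proof}

\section{The Proof of the Positivity Lemma}\label{posproof}

The three orders need not separate $A$ from $B$. We show that almost every edge
nevertheless has a row whose pointer is separated from many of the bits it might
select.

\begin{proof}[Proof of Lemma~\ref{positivity}]
Adding constant OBDDs if necessary, assume that there are exactly three. By
Lemma~\ref{halving}, choose $A'\subseteq A$ and $B'\subseteq B$, of density
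$2^{-k-3}$ in their pools, that are separated by all three orders. This choice is
made before the layout is drawn. For a row $i$ of a live edge, let
\[
P_i=\{j\in[L]:\ a_{ij}\in A'\text{ and }b_{ij}\in B'\}.
\]
Call the row \emph{hidden} if $x_i\in P_i$ and $|P_i|\ge m$. Let $H$ be the set
of hidden rows.

\medskip\noindent\emph{Most edges have a hidden row.}
Call an edge \emph{eligible} if it is live and fair for both $A'$ and $B'$. By
Lemma~\ref{fair}(1), at most $2D$ edges are not eligible. Consider a slot of an
eligible edge in the experiment of Definition~\ref{layout}. Whatever the earlier
choices were, fairness and Lemma~\ref{fair}(2) show that its first address names
a variable of $A'$ with probability at least
\[
\frac{2^{-k-4}-2^{-k-5}}{2^{-k+1}}=2^{-6}.
\]
The same holds for its second address and $B'$.

Reveal each $x_i$ together with the addresses of row $i$. Conditioned on all
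earlier rows, a row of an eligible edge has $x_i\in P_i$ with probability at
least $2^{-12}$. The probability that $x_i\in P_i$ and $|P_i|<m$ is at most
$m/L=1/t\le2^{-13}$. So the row is hidden with conditional probability at least
$2^{-13}$.

A fixed set of at least $D$ eligible edges therefore has no hidden row with
probability at most $\exp(-2^{-13}rD)=e^{-5.12n}\le2^{-7n}$. There are $2^{2n}$
sets of edges. Hence, except with probability $2^{-5n}$,
\begin{equation}\label{fewexposed}
\text{at most $3D$ edges, counting the dead ones, have no hidden row.}
\end{equation}

\medskip\noindent\emph{Bounding the negative part.}
Condition on the layout, on a set $H$ satisfying \eqref{fewexposed}, and on the
pointers outside $H$. The pointers $x_i$ with $i\in H$ are now independent, and
each is uniform on $P_i$.

Fix also all bits of $y$ other than the $y_{ij}$ with $i\in H$ and $j\in P_i$.
This fixes $y[x]$ outside $H$, and so restricts $W$ to a function $W'$ on
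$\{0,1\}^H$. By \eqref{fewexposed}, fixing at most $D$ further rows determines at
most $4D$ edges in all. By Lemma~\ref{mass}, $W'$ satisfies the hypotheses of
Corollary~\ref{negative}, with one block of $|P_i|\ge m$ bits for each $i\in H$.

The remaining pointers affect only variables of $A'$, and the remaining bits of
$y$ affect only variables of $B'$. Apply Lemma~\ref{rectangles} to the three
OBDDs and intersect the resulting rectangles. This shows that the restriction of
$Q\cap(\cX\times G)$ is a disjoint union of at most $2^{3n}$ rectangles. For each
value of the remaining pointers, the corresponding set of tables is a disjoint
union of second factors of these rectangles. Those factors do not depend on the
remaining pointers, so Corollary~\ref{negative} applies to each of them.

The function $a\mapsto a^-$ is subadditive and convex. Summing over the
rectangles and then averaging over the fixed bits of $y$, we obtain
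\[
\E\big[\nu_x(Q(x)\cap G)^-\big]\le2^{3n}10^\ell\theta^{20}\le\theta^{19}
\]
under our conditioning. By Markov's inequality, the probability in the lemma is
at most $2^{-5n}+\theta^6\le2^{-4n}$.
\end{proof}

\section{The Proof of the Cleaning Lemma}\label{cleanproof}

\subsection{Finding a Second Pointer Vector}

Identify $\sigma\in[t]^\ell$ with the subset $\{(i,\sigma_i):i\in[\ell]\}$ of
$[\ell]\times[t]$. Say that $\sigma$ and $\sigma'$ are \emph{far apart} if they
agree in at most $\lambda\ell$ coordinates.

\begin{definition}
Let $\Sigma\subseteq[t]^\ell$. An element $\sigma\in\Sigma$ is \emph{trapped} in
$\Sigma$ if there is a set $P\subseteq[\ell]\times[t]$, of size at most $\ell$
and disjoint from $\sigma$, that meets every $\sigma'\in\Sigma$ far apart from
$\sigma$.
\end{definition}

The next lemma is a set-pair argument in the manner of Bollob\'as~\cite{Bol}.

\begin{lemma}\label{trapped}
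For every $\Sigma$, at most $4^{-\ell}t^\ell$ elements are trapped in $\Sigma$.
\end{lemma}
\begin{proof}
Choose a witness $P_\sigma$ for each trapped $\sigma$. Let $U$ be a uniformly
random subset of $[\ell]\times[t]$. Say that $U$ \emph{captures} a trapped
$\sigma$ if $\sigma\subseteq U$ and $P_\sigma\cap U=\emptyset$. This has
probability at least $4^{-\ell}$.

If $U$ captures both $\sigma$ and $\sigma'$, then $\sigma'$ misses $P_\sigma$, so
the two agree in more than $\lambda\ell$ coordinates. Thus any one $U$ captures
at most $2^\ell t^{\ell-\lambda\ell}=16^{-\ell}t^\ell$ elements. Taking
expectations, the number of trapped elements is at most
$4^\ell\cdot16^{-\ell}t^\ell$.
\end{proof}

\subsection{Intersecting Two Certificates}

\begin{proof}[Proof of Lemma~\ref{cleaning}]
Call a partial assignment $\pi$ to the rows \emph{good} if $|\pi|\le2D$ and
$\langle\pi\rangle>0$. Since $W$ is integer valued, a good $\pi$ has
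$\langle\pi\rangle\ge2^{-\ell}$. The number $\langle\pi\rangle$ is the sum of the
corresponding numbers for the extensions of $\pi$ to any given larger domain.
Together with Lemma~\ref{mass}(2), this gives two closure properties. A good
assignment has a good extension to any larger domain of size at most $2D$, and
every restriction of a good assignment is good.

\medskip\noindent\emph{Step 1: certificates for small mass.}
Apply Lemma~\ref{decomposition} with the $\ell$ rows as blocks. Let $X$ be the
set of all $x$ such that
\[
\nu_x(Y)\le\theta^{10}
\qquad\text{and}\qquad
\tail(Y,x,I)\le\theta^{10}\ \text{ for all }I\subseteq[\ell].
\]
By Markov's inequality and a union bound over $I$,
\begin{equation}\label{outside}
\Pr_x\big[\nu_x(Y)\le\theta^{10}\text{ and }x\notin X\big]
\le10^\ell\theta^{10}\le\theta.
\end{equation}

Let $x\in X$, let $\pi$ be good, and use the decomposition with $I=\dom\pi$.
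Every term outside the tail has $|\rho|\le3D$, and hence
$\langle\rho\rangle\ge0$. The term $\rho=\pi$ is one of these. Therefore
\[
\theta^{10}\ge\nu_x(Y)=\sum_\rho c_\rho\langle\rho\rangle
\ge2^{-\ell}c_\pi-2^\ell\theta^{10}.
\]
By Lemma~\ref{decomposition}(4), there is an $(x,\pi)$-cascade $K_{x,\pi}$ with
$\mu(Y\cap K_{x,\pi})=2^{-\ell}c_\pi\le2^{\ell+1}\theta^{10}$. Define the
\emph{certificate} of $x$ by
\[
T_x=Y\cap\bigcup_{\pi\text{ good}}K_{x,\pi}\quad\text{for }x\in X,
\qquad\qquad T_x=\emptyset\quad\text{for }x\notin X.
\]
Then $\mu(T_x)\le3^\ell2^{\ell+1}\theta^{10}\le\theta^9$ for every $x$.

\medskip\noindent\emph{Step 2: discarding the tables that lie in many
certificates.}
Let $h(y)=\Pr_x[y\in T_x]$, so that $\E h\le\theta^9$. Define
\[
Y'=\{y\in Y:\ h(y)\le\theta^8\}.
\]
Markov's inequality gives $\mu(Y\setminus Y')\le\theta$. For independent $x$ and
$x'$,
\begin{equation}\label{square}
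\E_{x,x'}\,\mu(Y'\cap T_x\cap T_{x'})=\E[\one_{Y'}h^2]\le\theta^{17}.
\end{equation}

\medskip\noindent\emph{Step 3: choosing the pointers in two stages.}
Identify $[L]$ with $[t]\times[m]$. A table then consists of $t\ell$ small blocks
of $m$ bits, indexed by $[\ell]\times[t]$ and listed row by row. Let
$\xi\in[m]^{[\ell]\times[t]}$ choose one position in every small block. For
$\sigma\in[t]^\ell$, define $\xi^\sigma\in\cX$ by
$(\xi^\sigma)_i=(\sigma_i,\xi_{i,\sigma_i})$. If $\xi$ and $\sigma$ are
independent and uniform, then $\xi^\sigma$ is uniform. We ask for three
properties of the pair $(\xi,\sigma)$.
\begin{enumerate}
\item[(i)] $\mu(Y'\cap T_{\xi^\sigma}\cap T_{\xi^{\sigma'}})\le\theta^{14}$ for
every $\sigma'$ far apart from $\sigma$.
\item[(ii)] In the decomposition over the small blocks,
$\tail(Y',\xi,\emptyset)\le\theta^{14}$.
\item[(iii)] $\sigma$ is not a trapped element of
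$\Sigma_\xi=\{\sigma':\xi^{\sigma'}\in X\}$.
\end{enumerate}

For (i), fix $\sigma$ and $\sigma'$ far apart. The pair
$(\xi^\sigma,\xi^{\sigma'})$ reveals at least $2\ell-\lambda\ell$ entries of
$\xi$. By \eqref{params}, it takes any given value with probability at most
\[
m^{-2\ell+\lambda\ell}=t^{2\ell}\theta^{-1}\cdot L^{-2\ell}.
\]
So by \eqref{square}, the measure in (i) has expectation at most
$t^{2\ell}\theta^{16}$ over $\xi$. Markov's inequality and a union bound over
$\sigma'$ show that (i) fails with probability at most
$t^{3\ell}\theta^2\le\theta$.

The set $Y'$ does not depend on $\xi$. By Lemma~\ref{decomposition}(2), property
(ii) fails with probability at most $5^{t\ell}\theta^6\le\theta$. By
Lemma~\ref{trapped}, applied for each $\xi$, property (iii) fails with
probability at most $4^{-\ell}$.

Together with \eqref{outside}, these failure probabilities add up to at most
$3\theta+4^{-\ell}\le2^{-\ell}$. It remains to show that if $x=\xi^\sigma$ lies
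in $X$ and (i)--(iii) hold, then $\nu_x(Y')\le\theta^{13}$.

\medskip\noindent\emph{Step 4: bounding the mass.}
From here on, $c_\rho$ denotes the coefficients of the decomposition in (ii), so
$\rho$ is a partial assignment to $[\ell]\times[t]$. Let $\rho^\sigma$ be the
partial assignment to the rows given by $(\rho^\sigma)_i=\rho_{i,\sigma_i}$, and
let $P_\rho=\dom\rho\setminus\sigma$. The vector $y[x]$ consists of the
coordinates of $y[\xi]$ indexed by $\sigma$. So Lemma~\ref{decomposition}(1)
gives
\begin{equation}\label{expand}
\nu_x(Y')=\sum_\rho c_\rho\,2^{-|P_\rho|}\,\langle\rho^\sigma\rangle.
\end{equation}
We claim that
\begin{equation}\label{coefficient}
c_\rho\le2^{t\ell}\theta^{14}
\qquad\text{whenever }|\rho|\le D\text{ and }\langle\rho^\sigma\rangle>0.
\end{equation}

Fix such a $\rho$. We have $\sigma\in\Sigma_\xi$ and $|P_\rho|\le\ell$. By (iii),
some $\sigma'\in\Sigma_\xi$ is far apart from $\sigma$ and disjoint from
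$P_\rho$. Put $x'=\xi^{\sigma'}\in X$ and $J=\{i:\sigma_i=\sigma'_i\}$, so that
$|J|\le\lambda\ell\le D$. The assignment $\rho^\sigma$ is good. Extend it to a
good $\pi$ with domain $\dom\rho^\sigma\cup J$, and let $\pi'$ be the restriction
of $\pi$ to $J$. Then $\pi'$ is good as well.

We merge $K_{x,\pi}$ and $K_{x',\pi'}$ into one cascade $K$ on the small blocks,
using the following rules.
\begin{itemize}
\item Block $(i,\sigma_i)$ gets the rule of $K_{x,\pi}$ for row $i$. If $\rho$
fixes this block, the rule is the constant $\pi_i=\rho_{i,\sigma_i}$.
\item For $i\notin J$, block $(i,\sigma'_i)$ gets the rule of $K_{x',\pi'}$ for
row $i$. The assignment $\rho$ does not fix this block, because $\sigma'$ misses
$P_\rho$.
\item Every other block gets a constant rule, equal to the value of $\rho$ if
$\rho$ fixes the block.
\end{itemize}
A rule for row $i$ depends only on later rows, and hence only on later small
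blocks. So $K$ is a $(\xi,\rho)$-cascade. It imposes every equation of
$K_{x,\pi}$, and every equation of $K_{x',\pi'}$ for rows outside $J$. For
$i\in J$ the two cascades have the same equation, namely $y_{i,x_i}=\pi_i$. Thus
$K\subseteq K_{x,\pi}\cap K_{x',\pi'}$. By Lemma~\ref{decomposition}(3) and (i),
\[
c_\rho\le2^{t\ell}\mu(Y'\cap K)\le2^{t\ell}\mu(Y'\cap T_x\cap T_{x'})
\le2^{t\ell}\theta^{14}.
\]
This proves \eqref{coefficient}.

The sum \eqref{expand} has $3^{t\ell}$ terms, and
$|\langle\rho^\sigma\rangle|\le2^\ell$ in each. Bound the positive terms with
$|\rho|\le D$ by \eqref{coefficient}, and the terms with $|\rho|>D$ by (ii). This
gives
\[
\nu_x(Y')\le2^\ell\big(6^{t\ell}+1\big)\theta^{14}\le\theta^{13}.\qedhere
\]
\end{proof}

\section{Debriefing}\label{debrief}

The limit on the orders of shared lines is used in one place. The discarded
tables must not depend on $x$, so the sets $Z_j(x)$ for a shared line must be
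assembled from a short list of sets that can all be cleaned in advance. In an
order that interleaves $A$ and $B$, a small OBDD can test whether $y$ contains a
copy of $x$, and then no such list exists. Unshared lines are never cleaned, so
their orders are unrestricted.

Apart from the positivity lemma, the proof of Theorem~\ref{main} is about
rectangles rather than OBDDs. The standard translation from monotone circuits to
rectangles (cf.~\cite{GGKS}) therefore gives a circuit lower bound.

\begin{corollary}\label{monotone}
There is an explicit family of monotone functions in $\mathrm{NP}$ whose member
on $N$ bits requires monotone circuits of size $2^{\Omega(N)}$.
\end{corollary}
\begin{proof}
Define $W$ and $\nu_x$ as before, with every edge live. For a vertex $v$, let
$x|_v\in[L]^{4r}$ list the pointers in the rows of the four edges at $v$. The
function $f$ has one input bit $u_{v,\alpha}$ for each vertex $v$ and each
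$\alpha\in[L]^{4r}$, so $N=L^{4r}n=O(n)$. Put $f(u)=1$ if some $x\in\cX$ has
$u_{v,x|_v}=1$ for all $v$.

For $x\in\cX$, let $u^x$ have ones exactly at the positions $(v,x|_v)$. For
$y\in\cY$, let $w^y_{v,\alpha}=1$ exactly when the bits of $y$ selected by
$\alpha$ have the parity required at $v$. Then $f(u^x)=1$, and $f(w^y)=0$ because
the equations are inconsistent.

Suppose that a monotone circuit of fan-in two computes $f$ with $S\le2^n$ nodes,
counting the inputs. For the function $f_j$ at node $j$, define the rectangle
\[
Z_j=\{x:f_j(u^x)=1\}\times\{y:f_j(w^y)=0\}.
\]
The rectangle of an AND or OR gate is covered by the rectangles of its two
inputs, and the rectangle of the output is $\cX\times\cY$. For an input
$u_{v,\alpha}$, the set $Z_j(x)$ is either empty or the set of $y$ for which
$\zeta(y[x])$ violates the equation at $v$. By Lemma~\ref{base}, its mass is $0$.

Now run the proof of Theorem~\ref{main} on these sets. Treat each input as a
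clause and each gate as a shared line consisting of one rectangle. Only the
appeal to Lemma~\ref{positivity} has to be replaced. Each set in (a)--(c) now
takes at most eight values as $x$ varies. By Corollary~\ref{negative} and
Markov's inequality, each of these requirements fails with probability at most
$8\cdot10^\ell\theta^7\le2^{-4n}$. The rest of the proof is unchanged and gives a
contradiction. Hence $S>2^n$.
\end{proof}

\appendix

\section{Proofs and Calculations for Section~\ref{cnf}}

\begin{proof}[Proof of Lemma~\ref{base}]
The function $W_0$ is a sum of at most $2^n$ terms equal to $\pm1$, which gives
the first two claims. Write $\chi_U=\prod_{v\in U}\chi_v$. Up to sign, $\chi_U$
equals $\prod_{e\in\partial U}(-1)^{\zeta_e}$. Hence $\E[\chi_U\mid\pi]=0$ unless
$\partial U\subseteq\dom\pi$, in which case $\pi$ determines the value
$\chi_U(\pi)$. So
\[
\E[W_0\mid\pi]=\sum_{U\in\mathcal U}\chi_U(\pi),
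\qquad\text{where }\
\mathcal U=\{U:\ |U|<n/2,\ \partial U\subseteq\dom\pi\}.
\]
If $\pi$ is empty, then \eqref{expansion} gives $\mathcal U=\{\emptyset\}$, so
$\E W_0=1$.

In general, \eqref{expansion} shows that every $U\in\mathcal U$ has
$|U|\le4|\pi|<n/4$. Since
$\partial(U\triangle U')=\partial U\triangle\partial U'$, the family $\mathcal U$
is a group under symmetric difference. The map $U\mapsto\chi_U(\pi)$ is a
character of this group, so its sum is $|\mathcal U|$ if the character is trivial
and $0$ otherwise. If $\pi$ violates the equation at $v$, then
$\{v\}\in\mathcal U$ and $\chi_v(\pi)=-1$, so the sum is $0$.
\end{proof}

\section{Proofs and Calculations for Section~\ref{layouts}}

\begin{proof}[Proof of Lemma~\ref{halving}]
Consider the first order. Take its shortest initial segment that contains half of
$A$ or half of $B$; by symmetry, say half of $A$. At least half of $B$ comes
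after this segment. Keep the half of $A$ inside the segment and a half of $B$
outside it. Repeat with each remaining order. Passing to subsets preserves
separation by the earlier orders.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{fair}]
For part 1, let $f(v)$ be the fraction of the bin at $v$ that lies in $C$. Then
$\E f=\alpha$ and $\|f\|\le1$. If $v$ is the home of $e$, then
$\omega_e(C)=(M^\kappa f)(v)$. If $e$ is not fair, this value differs from
$\alpha$ by at least $\alpha/2\ge2^{-k-4}$. By \eqref{expansion} and Chebyshev's
inequality, that happens at no more than $2^{2k+8}(7/8)^{2\kappa}n$ vertices.
Each vertex is the home of at most four edges. By \eqref{kappa}, at most
$n/200=D/2$ edges are not fair.

For part 2, a given bin can be reached by a walk of length $\kappa$ from at most
$4^\kappa$ vertices. Each of these is the home of at most four edges, and each
edge has $rL$ slots. So at most $4^{\kappa+1}rL$ of the $8^\kappa$ variables in
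the bin are named. By \eqref{kappa}, this is at most a $2^{-k-5}$ fraction of the
bin. A random address is uniform within the bin that it reaches, and the claim
follows.
\end{proof}

\end{document}
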